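# Exponential lower bounds for canonical representations of surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Call a representation of a closed genus $g$ surface group *MCG-finite* if its conjugacy class has finite orbit under the mapping class group. Landesman and Litt proved that such a representation has finite image if its rank is less than $\sqrt{g+1}$. We show that, for large $g$, the least rank of an MCG-finite representation with infinite image is exactly $2g-1$, and the least rank of a semisimple one is exponential in $g$. We deduce exponential lower bounds for non-isotrivial abelian schemes over a very general curve and for faithful linear representations of mapping class groups.

## 1. Introduction

Let $\Sigma_g$ be a closed oriented surface of genus $g\ge2$, and let $\pi=\pi_1(\Sigma_g)$. All representations are complex and finite-dimensional.

### Previous results

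Landesman and Litt proved that MCG-finite representations of rank less than $\sqrt{g+1}$ have finite image [LL2, Theorem 1.2.1]. They gave examples with infinite image: a non-semisimple one of rank $2g+1$, and semisimple ones of exponential rank. They left the true thresholds open [LL2, Remark 1.2.2 and Figure 1].

They also proved that, on a very general curve, a local system of geometric origin with infinite monodromy has rank at least $2\sqrt{g+1}$, and a non-isotrivial abelian scheme has relative dimension at least $\sqrt{g+1}$ [LL1, §1.2]. To my knowledge these square-root bounds are the best known. For representations of $\mathrm{Mod}_g$ itself, Korkmaz's range $3g-3$ was recently extended by a study of kernels in dimension at most $g(g-1)$ [K].

### New results

**Theorem A.** *A semisimple MCG-finite representation of $\pi$ of rank $r$ has finite image if*
$$400\,g\,r^6<(8/7)^{\lfloor g/2\rfloor}.$$
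*In particular, this holds if $g\ge2100$ and $r\le e^{g/100}$.*

The Kodaira–Parshin construction gives semisimple examples with infinite image and rank at most $6^{2g}(6g-2)$; see §6. So the least rank is $e^{\Theta(g)}$.

**Theorem B.** *For $g\ge10^7$, the least rank of an MCG-finite representation of $\pi$ with infinite image is exactly $2g-1$.*

**Corollary C.** *Let $g\ge2100$.*

1. *On a very general smooth projective curve of genus $g$, every local system of geometric origin with infinite monodromy has rank greater than $e^{g/100}$. Every non-isotrivial abelian scheme over such a curve has relative dimension greater than $\frac12e^{g/100}$.*
2. *$\mathrm{Mod}_{g+1}$ has no faithful representation of dimension at most $e^{g/200}$.*

The constants are not optimized. Unlike [LL1, LL2], we do not treat punctured surfaces, and the bounds in those papers remain better in small genus.

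### Method

One step of our proof resembles [LL3]: we turn a finite orbit into a holomorphic object on a family of curves, and rule that object out using the fact that the derivative of the period map is multiplication of one-forms. In [LL3] the object is a twisted one-form, and the last step is Clifford's theorem, which limits the rank. Here the object is a bidifferential with a pole on the diagonal, and the obstruction does not depend on the rank (§3).

This argument applies to representations with finite orbit *as homomorphisms*. We reach that situation on subsurfaces by an averaging process in a CAT(0) space, which gains a constant factor for each handle it uses (§5). We glue the subsurfaces together in §4.

## 2. Results we quote

We use standard facts on mapping class groups from [FM]. We write $\mathrm{Mod}_h^1$ for the group of a genus $h$ surface with one boundary component, and $\mathrm{Mod}_{h,n}$ for the pure group with $n$ marked points. Thus $\mathrm{Mod}_{g,1}=\mathrm{Aut}^+(\pi)\supset\pi$.

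**(C) Complete curves.** Let $h\ge3$, and let $M'$ be a connected finite étale cover of the moduli space of genus $h$ curves with level 3 structure. Any two points of $M'$ lie on an irreducible complete curve, and the Hodge line bundle has positive degree on such a curve. This follows by taking complete intersections in the normalized Satake compactification, whose boundary has codimension at least two.

**(P) The period map.** Consider a family of curves with a local symplectic homology basis, normalized one-forms $\omega_j$, and period matrix $\Pi$. Then $d\Pi_{jk}=\kappa(\omega_j\omega_k)$. Here $\kappa$ is the suitably normalized transpose of the Kodaira–Spencer map, taking fibrewise quadratic differentials to one-forms on the base. See [LL3, §3].

**(S) Shafarevich morphisms** ([E]; see also [DY]). Let $Y,Z_1,\dots,Z_s$ be connected smooth projective varieties, with morphisms $Z_i\to Y$. Let $\tau$ be a semisimple representation of $\pi_1Y$ that is trivial on each $\pi_1Z_i$. Then there is a morphism $f$ from $Y$ to a projective space such that:

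- $f$ is constant on each $Z_i$;
- $\tau$ has finite image on the fundamental group of every connected smooth subvariety on which $f$ is constant.

One takes Eyssidieux's Shafarevich morphism, which has projective target, for the set of semisimple representations of the given rank that are trivial on all $\pi_1Z_i$. This set is absolutely closed and defined over $\mathbb Q$.

**(H) Harmonic maps** [Cor, Sa]. Let $Y$ be compact Kähler, and let $\pi_1Y\to\mathrm{PGL}_r(\mathbb C)$ have reductive Zariski closure. Then there is an equivariant harmonic map from the universal cover to the symmetric space of $\mathrm{PGL}_r(\mathbb C)$. Equivariant harmonic maps minimize energy and are pluriharmonic.

**(F) Filtrations** [Co, §2]. Any two decreasing $\mathbb R$-filtrations $p,p'$ of a finite-dimensional vector space $E$ are split by a common basis. If the basis vectors have weights $t_i$ and $t'_i$, put $d(p,p')^2=\sum(t_i-t_i')^2$. This makes the set of filtrations a complete CAT(0) space on which $\mathrm{GL}(E)$ acts by isometries. The midpoint of $p$ and $p'$ has weights $(t_i+t_i')/2$. We write $p^t$ for the span of the basis vectors of weight at least $t$.

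**(B) Barycentres** [St, §§4, 6]. In a complete CAT(0) space, the barycentre $b$ of $p_1,\dots,p_n$ satisfies
$$d(y,b)^2+\tfrac1n\sum_i d(b,p_i)^2\le\tfrac1n\sum_i d(y,p_i)^2\quad\text{for all }y.$$
Moving one $p_i$ by a distance $s$ moves $b$ by at most $s/n$.

**(M) Big monodromy** [LLS, Theorem 1.9]. Let $W$ be an irreducible representation of $\pi$ with finite image, and suppose $g\ge2\dim W+2$. The stabilizer in $\mathrm{Aut}^+(\pi)$ of the homomorphism $\pi\to\mathrm{GL}(W)$ acts on $H^1(\pi,W)$. The identity component of the Zariski closure of its image is the full special linear, symplectic or special orthogonal group of $H^1(\pi,W)$.

## 3. Finite orbits without conjugation

**Theorem 3.1.** *Let $F$ be the fundamental group of a surface of genus $h\ge3$ with one boundary component, based on the boundary. If a homomorphism $\sigma:F\to\mathrm{GL}_r(\mathbb C)$ has finite orbit under $\mathrm{Mod}_h^1$, then it has finite image.*

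The analogue for closed pointed surfaces is proved in [BKMS]. There the mapping class group contains all inner automorphisms, which is not the case here.

By (C), choose a smooth family $\mathcal C\to B$ of genus $h$ curves over a smooth projective curve, such that the Hodge line bundle has positive degree and the Jacobian of some fibre has endomorphism ring $\mathbb Z$. Put $X=\mathcal C\times_B\mathcal C$, and let $\Delta\subset X$ be the diagonal.

**Lemma 3.2.** *Every nonzero effective divisor on $X$ meets $\Delta$.*

Examining a thickening of the diagonal is suggested by Keel's example [Ke]. The second half of the proof recovers the known fact, due to Zhao, that such a family has no relative projective structure; see the account in [Z], and compare [BFPT].

*Proof.* Suppose $D\ne0$ is effective and misses $\Delta$. Then $D$ contains no fibre of $X\to B$, so it cuts out a nonzero effective divisor $D_b$ on each fibre $C_b\times C_b$.

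On the fibre with endomorphism ring $\mathbb Z$, the Néron–Severi group is generated by the two rulings and the diagonal. The cohomology class of $D_b$ is locally constant in $b$. Hence there is an integer $m$ such that, for every $b$,
$$\mathcal O(D_b)\cong(L_1\boxtimes L_2)(m\Delta)$$
for some line bundles $L_1,L_2$ on $C_b$. Restricting to the diagonal gives $L_1\otimes L_2\cong K^m$, where $K$ is the relative canonical bundle.

Let $D^t$ be the transpose of $D$, and put $\mathcal L=(K\boxtimes K)(2\Delta)$. Then $\mathcal O(D+D^t)$ and $\mathcal L^m$ agree on every fibre. Intersecting with the rulings shows that $m>0$. The two bundles differ by a pullback from $B$. Both are trivial on $\Delta$, so they are isomorphic.

Let $s$ be the section of $\mathcal L^m$ with divisor $D+D^t$, normalized to equal $1$ in the canonical trivialization $dz\,dw/(z-w)^2$ of $\mathcal L|_\Delta$. By uniqueness, $s$ is symmetric. Near $\Delta$ it has a unique $m$-th root $\Omega$ equal to $1$ on $\Delta$. A symmetric function vanishing on the diagonal vanishes there to second order. So, in a fibre coordinate,
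$$\Omega=\Big(\frac1{(z-w)^2}+\text{holomorphic}\Big)dz\,dw .$$

Locally on $B$, choose a symplectic homology basis $\mathbf a=(a_j,b_j)$. Let $\Omega_{\mathbf a}$ be the classical normalized bidifferential [Fa]. It has the same polar part as $\Omega$, its $a_j$-periods vanish, its $b_j$-periods are $2\pi i\,\omega_j$, and it varies holomorphically. The restriction $(\Omega_{\mathbf a}-\Omega)|_\Delta$ is a holomorphic fibrewise quadratic differential. Put
$$\theta_{\mathbf a}=\tfrac1{2\pi i}\,\kappa\big((\Omega_{\mathbf a}-\Omega)|_\Delta\big).$$

Let $\mathbf a'$ be another basis, with $a_j'=\sum_k(P_{jk}b_k+Q_{jk}a_k)$. Comparing $a'$-periods gives
$$\Omega_{\mathbf a'}-\Omega_{\mathbf a}=-2\pi i\sum_{j,k}\big((P\Pi+Q)^{-1}P\big)_{jk}\,\omega_j(z)\,\omega_k(w).$$
By (P),
$$\theta_{\mathbf a'}-\theta_{\mathbf a}=-\operatorname{tr}\big((P\Pi+Q)^{-1}P\,d\Pi\big)=-d\log\det(P\Pi+Q).$$
The functions $\det(P\Pi+Q)^{-1}$ are the transition functions between the frames $\omega_1\wedge\dots\wedge\omega_h$ of the Hodge line bundle. So the $\theta_{\mathbf a}$ define a holomorphic connection on that bundle. It therefore has degree zero, a contradiction. ∎

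**Lemma 3.3.** *Let $\tau$ be a representation of $\pi_1(X\setminus\Delta)$ with finite image on the fundamental group of a punctured tubular neighbourhood of $\Delta$. Then $\tau$ has finite image.*

*Proof.* By Selberg's lemma, there is a connected finite étale cover of $X\setminus\Delta$ on which $\tau$ has torsion-free image. Given any such cover, let $Y$ be the normalization of $X$ in it. Since $\Delta$ is smooth, $Y$ is smooth and the preimage of $\Delta$ is a disjoint union of smooth divisors $Z_i$.

On a punctured neighbourhood of $Z_i$, the image of $\tau$ is finite and torsion-free, hence trivial. So $\tau$ descends to $\pi_1Y$ and is trivial on each $\pi_1Z_i$.

Any morphism from $Y$ to a projective space that is constant on each $Z_i$ is constant. Otherwise a general hyperplane would pull back to a nonzero effective divisor missing every $Z_i$, and its image in $X$ would contradict Lemma 3.2.

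By (S), the semisimplification of $\tau$ on $\pi_1Y$ therefore has finite image. Passing to a larger cover, we may assume that $\tau(\pi_1Y)$ is unipotent. If this group is nontrivial, it surjects onto $\mathbb Z$, so the groups $H_1(Z_i,\mathbb Q)$ do not span $H_1(Y,\mathbb Q)$. Then the quotient of $\mathrm{Alb}(Y)$ by the sum of the images of the $\mathrm{Alb}(Z_i)$ is a nonzero abelian variety. The map from $Y$ to this quotient is nonconstant and contracts each $Z_i$, a contradiction. ∎

*Proof of Theorem 3.1.* Let $\hat\sigma$ be the direct sum of the homomorphisms in the orbit of $\sigma$. Put $Q=\hat\sigma(F)$, and let $A$ be the linear span of $Q$. The group $\mathrm{Mod}_h^1$ acts on $Q$ and on $A$ through a finite group, by permuting the summands.

Identify $F$ with $\pi_1(\Sigma_h\setminus\{y\},x)$, on which $\mathrm{Mod}_{h,2}$ acts. This group is generated by two subgroups. One is the point-pushing group $F$, acting by inner automorphisms. The other is the image of $\mathrm{Mod}_h^1$, which is the stabilizer of a circle enclosing $x$ and $y$. Both preserve the kernel of $\mathbb C[F]\to A$, so we obtain $\tau:\mathrm{Mod}_{h,2}\to\mathrm{GL}(A)$.

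Pull $\tau$ back to $\pi_1(X\setminus\Delta)$. The fundamental group of a punctured neighbourhood of $\Delta$ maps into the stabilizer of the circle, so Lemma 3.3 applies. Restricting to a fibre of the projection $X\setminus\Delta\to\mathcal C$ shows that $\tau(F)$ is finite.

Thus the centre of $Q$ has finite index, and $[Q,Q]$ is finite by Schur's theorem. Finally, $Q^{ab}\otimes\mathbb Q$ is a quotient of the irreducible symplectic representation $H_1(F,\mathbb Q)$ on which $\mathrm{Mod}_h^1$ acts through a finite group. It is therefore zero, and $Q$ is finite. ∎

## 4. Gluing

**Proposition 4.1.** *Let $g\ge6$, and let $\rho:\pi\to\mathrm{GL}(V)$ be irreducible and MCG-finite. Suppose an essential simple closed curve separates $\Sigma_g$ into $T_1$ and $T_2$, and the semisimplification of each $\rho|_{\pi_1T_i}$ has finite image. Then $\rho$ has finite image.*

*Proof.* The hypothesis implies that $\det\rho$ has finite order. Let $\Gamma\subset\mathrm{Aut}^+(\pi)$ be the stabilizer of the conjugacy class of $\rho$. It has finite index and contains $\pi$. By Schur's lemma, the projectivization of $\rho$ extends to $\tilde\rho:\Gamma\to\mathrm{PGL}(V)$. We regard $\tilde\rho$ as linear through its action on $\mathrm{End}\,V$. Any subgroup of $\Gamma$ containing $\pi$ acts irreducibly on $\mathbb P(V)$, so its image has reductive Zariski closure.

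*Step 1: the energy is constant.* For a marked complex structure on $\Sigma_g$, let $\mathcal E$ be the least energy of a $\rho$-equivariant map to the symmetric space of $\mathrm{PGL}(V)$ (compare [T]). This function descends to a cover $M'$ as in (C), chosen so that $\pi_1M'\subset\Gamma/\pi$.

Let $B\to M'$ be a map from a smooth complete curve. Then $\tilde\rho$ is defined on the total space of the family over $B$. Let $u$ be the pluriharmonic map given by (H). It is harmonic on each fibre. Pluriharmonicity also implies that the form
$$\sqrt{-1}\,\sum\langle\partial_ju,\partial_{\bar k}u\rangle\,dz^j\wedge d\bar z^k$$
is closed. Its integral over a fibre is a fixed multiple of $\mathcal E$. So $\mathcal E$ is constant on $B$, and by (C) it is constant on $M'$.

*Step 2: $\rho$ is unitary.* Choose a basis in which $\rho|_{\pi_1T_i}$ is block upper triangular with unitary diagonal blocks. Scale the basis vectors of the $j$-th block by $e^{-jt}$, and let $z_i(t)$ be the Hermitian metric making the scaled basis orthonormal. Each fixed element of $\pi_1T_i$ moves $z_i(t)$ by $O(e^{-t})$, while $d(z_1(t),z_2(t))=O(t)$.

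Fix a metric and a triangulation on each $T_i$. Send the vertices of its universal cover equivariantly to the orbit of $z_i(t)$, and extend by geodesic coning. This gives an equivariant map with Lipschitz constant $O(e^{-t})$.

Join $T_1$ and $T_2$ by a flat cylinder of fixed circumference and length $e^t$. On the cylinder, use the geodesic homotopy between the two boundary maps. By convexity of distance, the derivative around the cylinder is $O(e^{-t})$. The derivative along it is $O(te^{-t})$. The total energy is thus $O(t^2e^{-t})$, which tends to zero.

By Step 1, $\mathcal E=0$. So the harmonic map is constant and $\rho$ is unitary. In particular, each $\rho|_{\pi_1T_i}$ is semisimple, and hence has finite image.

*Step 3: multitwists in $\Gamma$ have finite order under $\tilde\rho$.* The invariant Hermitian form is unique up to scale, so $\tilde\rho$ is unitary. It remains to recall the known fact that Dehn twists act quasi-unipotently. A Dehn twist is central in the pure mapping class group of a subsurface of genus at least $3$, and that group is perfect. So in any representation of $\mathrm{Mod}_{g,1}$, the twist has determinant one on each of its generalized eigenspaces. Apply this to the representation induced from $\tilde\rho$.

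*Step 4: finiteness.* Choose a family of stable curves $\mathcal C\to B$ over a smooth projective curve, with smooth general fibre and with a fibre $C_1\cup C_2$ obtained by pinching our separating curve. Identify a nearby smooth fibre with $\Sigma_g$ accordingly. Let $\mathcal C^\circ$ be the union of the smooth fibres. It carries a monodromy map $\pi_1\mathcal C^\circ\to\mathrm{Aut}^+(\pi)$.

Take a pointed connected finite cover $Y^\circ\to\mathcal C^\circ$ whose fundamental group maps into $\Gamma$ and has torsion-free image under $\tilde\rho$. Let $Y\to\mathcal C$ be a smooth projective compactification with simple normal crossing boundary. By stable reduction, a loop around a boundary component has a power that maps to a multitwist. By Step 3 and torsion-freeness, $\tilde\rho$ descends to a semisimple representation of $\pi_1Y$.

Let $Y_0$ be the connected component of the preimage of $C_1\cup C_2$ to which the base point specializes. We claim that $\tilde\rho$ is trivial on the fundamental group of each irreducible component $Z$ of $Y_0$.

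Let $N_i$ be a small regular neighbourhood of $C_i$. The image of $\pi_1(N_i\cap\mathcal C^\circ)$ in $\mathrm{Aut}^+(\pi)$ is a group $H_i$ generated by $\pi_1T_i$ and a power of a Dehn twist centralizing it. By Steps 2 and 3, $\tilde\rho(H_i\cap\Gamma)$ is finite. The fundamental group of the whole family over a small punctured disc has image $\pi H_i$. Inside $\pi H_i$, every conjugate of $H_i$ is a conjugate by an element of $\pi\subset\Gamma$.

Now $Z$ maps into some $C_i$, and loops in $Z$ can be pushed into $Y^\circ$ while staying over $N_i$. So $\tilde\rho(\pi_1Z)$ lies in a conjugate of $\tilde\rho(H_i\cap\Gamma)$. It is finite and torsion-free, which proves the claim.

Let $f$ be the morphism given by (S) for the components of $Y_0$. Then $f^*\mathcal O(1)$ has degree zero on one fibre of the Stein factorization of $Y\to B$, hence on all fibres. So $f$ contracts these fibres. By (S), $\tilde\rho$ has finite image on a finite-index subgroup of $\pi$. Since $\det\rho$ has finite order, $\rho$ has finite image. ∎

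## 5. Averaging over handles

### Systems of loops

Let $R$ be $\Sigma_g$ minus an open disc, with base point in a boundary arc $J$. Write $R$ as a boundary connected sum of $g$ one-holed tori, so that
$$F=\pi_1R=F_{\{1\}}*\dots*F_{\{g\}}.$$
For $I\subset\{1,\dots,g\}$, let $F_I$ be generated by the corresponding factors. We write $F_{\le k}$ and $F_{>k}$ in the obvious way. The mapping class group $\mathrm{Mod}_{>k}\cong\mathrm{Mod}^1_{g-k}$ of the last $g-k$ handles acts on $F_{>k}$ and fixes $F_{\le k}$ pointwise. We regard representations of $\pi$ as representations of $F$.

Fix a model disc with $m$ holes, based on its outer boundary, with standard generators whose product is the outer boundary. An *$m$-system* $(x_1,\dots,x_m)$ is the image of these generators under an orientation-preserving based embedding in $R$ that meets $\partial R$ exactly in $J$ and has connected complement. Systems in $F_{>k}$ are defined in the same way using the last $g-k$ handles.

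We need the following facts, which are immediate from the definition and the change of coordinates principle [FM, §1.3].

- For $m\le g-k$, there are $m$-systems in $F_{>k}$, and $\mathrm{Mod}_{>k}$ acts transitively on them.
- Deleting an entry, or replacing two adjacent entries by their product, gives a system. So does the half-twist $(x_j,x_{j+1})\mapsto(x_{j+1},\,x_{j+1}^{-1}x_jx_{j+1})$.
- Each $F_{\{i\}}$ is generated by two 1-systems $a_i,a_i'$. We number the handles so that $(a_g,\dots,a_{k+1})$ is a system in $F_{>k}$ for every $k$.
- If $|I|=|I'|$, some element of $\mathrm{Mod}_g^1$ takes $F_I$ to $F_{I'}$.

### A random member of an orbit

Fix $\tau_0:F\to\mathrm{GL}(E)$ and a subgroup $G\subset\mathrm{GL}(E)$. Assume that the homomorphisms $\tau_0\circ\phi$, for $\phi\in\mathrm{Mod}_g^1$, lie in finitely many $G$-conjugacy classes. Let $\tau$ range over the union of these classes.

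For a function of $\tau$ invariant under $G$-conjugation, $\mathbb E$ denotes its uniform average over the classes. Probabilities are defined in the same way. This measure is $\mathrm{Mod}_g^1$-invariant. It is compatible with constructions such as $V\mapsto\mathrm{End}\,V$, since equivariant maps of finite transitive sets preserve uniform measure.

A filtration or subspace $p=p(\tau)$ of $E$ *has level $k$* if it depends only on $\tau|_{F_{\le k}}$, and $p(A\tau A^{-1})=A\,p(\tau)$ for all $A\in G$. We abbreviate $\tau(x)p(\tau)$ to $xp$.

For such a filtration, transitivity of $\mathrm{Mod}_{>k}$ has the following consequence. Any distance formed from $p$ and the entries of an $m$-system in $F_{>k}$ has a distribution independent of the system. In particular,
$$\delta(p)=\mathbb E\,d(p,xp)^2$$
does not depend on the 1-system $x$ in $F_{>k}$. Put $q=7/8$.

**Lemma 5.1.** *Let $p$ be a filtration of level $k\le g-14$, and let $p'$ be the midpoint of $p$ and $a_{k+1}p$. Then $p'$ has level $k+1$, and $\delta(p')\le q\,\delta(p)$.*

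*Proof.* The level of $p'$ is clear. Write $\delta=\delta(p)$, and put $\beta=\mathbb E\,d(zp,xp)^2$ for a 2-system $(z,x)$ in $F_{>k}$. We first show that $\beta\le\frac52\delta$.

Take a 14-system $(x_1,\dots,x_{14})$ in $F_{>k}$. Put $p_j=x_1\cdots x_jp$ for $0\le j\le14$, and let $b$ be the barycentre of these 15 points. For $i<j$, the product $x_{i+1}\cdots x_j$ is a 1-system, so $\mathbb E\,d(p_i,p_j)^2=\delta$. Summing (B) over $y=p_0,\dots,p_{14}$ gives
$$\sum_j\mathbb E\,d(p_j,b)^2\le7\delta.$$
Hence $\mathbb E\,d(p_j,b)^2\le7\delta/13$ for some $j$ with $1\le j\le13$.

Apply the half-twist at position $j$. It changes only the point $p_j$, which becomes $\hat p_j=x_1\cdots x_{j-1}x_{j+1}p$. Let $\hat b$ be the new barycentre. The new tuple is again a system, so $\mathbb E\,d(\hat p_j,\hat b)^2\le7\delta/13$. By (B), $d(b,\hat b)\le d(p_j,\hat p_j)/15$. The triangle inequality gives
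$$\tfrac{14}{15}\,d(p_j,\hat p_j)\le d(p_j,b)+d(\hat p_j,\hat b).$$
Since $d(p_j,\hat p_j)=d(x_jp,x_{j+1}p)$, we obtain
$$\beta\le\big(\tfrac{15}{14}\big)^2\cdot4\cdot\tfrac7{13}\,\delta\le\tfrac52\,\delta .$$

Now take $(z,x)=(a_{k+2},a_{k+1})$. The point $zp'$ is the midpoint of $zp$ and $zxp$. Applying the CAT(0) midpoint inequality to both midpoints gives
$$4\,d(p',zp')^2\le d(p,zp)^2+d(p,zxp)^2+d(xp,zxp)^2+d(xp,zp)^2-d(p,xp)^2-d(zp,zxp)^2 .$$
The elements $z$, $zx$, $x^{-1}zx$ and $x$ are 1-systems. Taking expectations gives $4\delta(p')\le\delta+\beta\le\frac72\delta$. ∎

For subspaces of $E$, put $\operatorname{dist}(\Lambda,\Lambda')=\dim(\Lambda+\Lambda')-\dim(\Lambda\cap\Lambda')$.

**Proposition 5.2.** *Let $N=\dim E$, let $\Lambda$ be a subspace of level $k$, and suppose $k+l\le g-14$. There is a subspace $\Phi$ of level $k+l$ with the following properties.*

1. *$\bigcap_\gamma\gamma\Lambda\subset\Phi\subset\sum_\gamma\gamma\Lambda$, where $\gamma$ runs over $F_{\le k+l}$.*
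2. *$\Phi$ is $F_{>k+l}$-invariant, except with probability at most $25gN^3q^l$.*
3. *$\mathbb E\operatorname{dist}(\Lambda,\Phi)\le576\;\mathbb E\operatorname{dist}(\Lambda,a_{k+1}\Lambda)$.*

*Proof.* Let $p_0$ be the filtration with weight $1$ on $\Lambda$ and weight $0$ on $E/\Lambda$. Then
$$\delta:=\delta(p_0)=\mathbb E\operatorname{dist}(\Lambda,a_{k+1}\Lambda)\le N.$$
Iterating Lemma 5.1 gives filtrations $p_j$ of level $k+j$ with $\delta(p_j)\le q^j\delta$, for $j\le l$.

The filtration $p_l$ has at most $N$ weights. So there is a least $t\in[\frac13,\frac23]$ at distance at least $1/(7N)$ from all of them. Put $\Phi=p_l^{\,t}$.

(1) Let $\Lambda_-$ and $\Lambda_+$ be the intersection and the sum in the statement. Consider the filtrations $p$ with weights in $[0,1]$ such that $\Lambda_-\subset p^s\subset\Lambda_+$ for $0<s\le1$. This set contains $p_0$ and is $F_{\le k+l}$-invariant. By (F) it is closed under midpoints. So it contains $p_l$.

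(2) Suppose $x\Phi\ne\Phi$. In a common splitting of $p_l$ and $xp_l$, some basis vector then has its two weights on opposite sides of $t$. Hence $d(p_l,xp_l)\ge2/(7N)$. For a 1-system $x$ in $F_{>k+l}$, Markov's inequality bounds the probability of this by $\frac{49}4N^3q^l$. The group $F_{>k+l}$ is generated by at most $2g$ such elements.

(3) We have $\mathbb E\,d(p_j,p_{j+1})^2\le q^j\delta/4$. By Minkowski's inequality,
$$\big(\mathbb E\,d(p_0,p_l)^2\big)^{1/2}\le\frac{\sqrt\delta}{2(1-\sqrt q)}\le8\sqrt\delta .$$
In a common splitting of $p_0$ and $p_l$, a basis vector lying in exactly one of $\Lambda$ and $\Phi$ has weights differing by at least $\frac13$. So $\operatorname{dist}(\Lambda,\Phi)\le9\,d(p_0,p_l)^2$. ∎

**Corollary 5.3.** *Let $W$ be a random member of the orbit of an MCG-finite representation of dimension $n$, and let $l\le g-14$. Except with probability at most $200gn^3q^l$, we have*
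$$\lambda(\gamma v)=\lambda(v)\quad\text{for all }v\in W^{F_{\le l}},\ \lambda\in(W^*)^{F_{\le l}},\ \gamma\in F_{>l}.$$
*If $W$ is unitary, this identity implies $W^{F_{\le l}}=W^F$.*

*Proof.* Let $F$ act on $E=W\oplus W$, trivially on the first summand and by the given action on the second. Let $G=\mathrm{GL}(W)$, acting diagonally. The diagonal $\Lambda\subset E$ has level $0$. Let $\Phi$ be given by Proposition 5.2.

By part (1), $\Phi$ contains $(v,v)$ and is killed by the functional $(u,u')\mapsto\lambda(u')-\lambda(u)$. If $\Phi$ is $F_{>l}$-invariant, it contains $(v,\gamma v)$, which gives the identity. Part (2) with $N=2n$ gives the probability bound.

In the unitary case, take $\lambda=\langle\,\cdot\,,v\rangle$. Then $\langle\gamma v,v\rangle=\langle v,v\rangle$, so $\gamma v=v$. ∎

## 6. Proof of Theorem A and Corollary C

**Lemma 6.1.** *Let $H\subset\mathrm{GL}_r(\mathbb C)$ be a reductive algebraic group. Let $\alpha$ be an automorphism of $H$ induced by conjugation in $\mathrm{GL}_r(\mathbb C)$ and trivial on $H/H^0$. If $\operatorname{tr}(y^{-1}\alpha^j(y))=r$ for all $y\in H$ and $j\ge1$, then $\alpha$ is the identity.*

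*Proof.* Take $y=e^{tX}$ with $X\in\mathfrak h=\mathrm{Lie}\,H$. The coefficient of $t^2$ gives $\operatorname{tr}((\alpha X-X)^2)=0$. The trace form on $\mathfrak h$ is nondegenerate and $\alpha$-invariant. Polarizing gives $(\alpha^{-1}-1)(\alpha-1)=0$, so $(\alpha-1)^2=0$ on $\mathfrak h$.

The automorphism $\alpha$ permutes the finitely many weights of the central torus of $H^0$ on $\mathbb C^r$. So it has finite order on the centre of $\mathfrak h$, and being unipotent, it is trivial there. On $[\mathfrak h,\mathfrak h]$, the derivation $\log\alpha=\alpha-1$ equals $\operatorname{ad}e$ for some $e$ with $(\operatorname{ad}e)^2=0$. By Jacobson–Morozov, $e=0$. Thus $\alpha$ is trivial on $H^0$.

For $y\in H$, put $s=y^{-1}\alpha(y)\in H^0$. The elements $y$ and $\alpha(y)$ induce the same conjugation on $H^0$, so $s$ is central in $H^0$, and hence semisimple. Also $\alpha^j(y)=ys^j$, so $\operatorname{tr}s^j=r$ for all $j\ge1$. Therefore $s=1$. ∎

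*Proof of Theorem A.* Irreducible summands of a semisimple MCG-finite representation are MCG-finite, so we may assume irreducibility. The numerical hypothesis forces $g\ge28$. Let $\rho:\pi\to\mathrm{GL}(V)$ be a random member of the orbit, and let $l\le g-14$.

Suppose the conclusion of Corollary 5.3 holds for $\mathrm{End}\,V$. We claim that the semisimplification $\sigma$ of $\rho|_{F_{>l}}$ has finite image.

Let $\Gamma\subset\mathrm{Mod}_{>l}$ be the finite-index stabilizer of the conjugacy class of $\rho$. For $\phi\in\Gamma$, write $\rho\circ\phi=A\rho A^{-1}$. Since $\phi$ fixes $F_{\le l}$, the matrix $A$ commutes with $\rho(F_{\le l})$. Taking $v=A^{-1}$ and $\lambda=\operatorname{tr}(A\,\cdot\,)$ gives
$$\operatorname{tr}\big(\rho(\gamma)^{-1}\rho(\phi\gamma)\big)=r\qquad(\gamma\in F_{>l},\ \phi\in\Gamma).$$
The same identity holds for $\sigma$.

Let $H$ be the Zariski closure of the image of $\sigma$, a reductive group. Since $\sigma\circ\phi$ is conjugate to $\sigma$, there is a unique automorphism $\alpha_\phi$ of $H$ with $\alpha_\phi\circ\sigma=\sigma\circ\phi$. For $\phi$ in a finite-index subgroup of $\Gamma$, it is trivial on $H/H^0$. For such $\phi$, the trace identity for the powers of $\phi$, Zariski density and Lemma 6.1 give $\sigma\circ\phi=\sigma$. Theorem 3.1 now proves the claim.

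The probability that $\rho|_{F_I}$ has semisimplification with infinite image depends only on $|I|$. We have shown that it is at most $200gr^6q^{\,g-|I|}$ when $|I|\ge14$. Apply this to $I=\{1,\dots,\lfloor g/2\rfloor\}$ and to its complement. The two probabilities sum to at most $400gr^6q^{\lfloor g/2\rfloor}<1$.

So some member of the orbit satisfies the hypothesis of Proposition 4.1 and has finite image. All members of the orbit have the same image up to conjugacy. ∎

**The upper bound.** We recall the Kodaira–Parshin construction. For a point $x$ of a genus $g$ curve $C$, consider the triple covers of $C$ that are totally ramified over $x$ and unramified elsewhere. They exist because a 3-cycle is a commutator in $S_3$. There are at most $6^{2g}$ of them, and each has genus $3g-1$ and no deck transformations.

As $x$ varies, the product of their Jacobians forms an abelian scheme over $C$. Its monodromy is MCG-finite by construction and semisimple by Deligne's theorem. It is infinite: otherwise the covers would be isotrivial by Torelli's theorem, contradicting the theorem of de Franchis. So Theorem A and Corollary C(1) are optimal up to the base of the exponential.

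*Proof of Corollary C.* (1) Let the moduli point of $C$ lie on no proper subvariety of $M_g$ defined over $\overline{\mathbb Q}$. Let $V$ be a local system on $C$ whose restriction to a dense open set $U$ is a summand of $R^if_*\mathbb C$, with $f$ smooth and proper over $U$.

Spread out $(C,U,f)$ over a smooth $\overline{\mathbb Q}$-variety $S$. The map $S\to M_g$ is dominant, so the image of $\pi_1S(\mathbb C)$ in $\mathrm{Mod}_g$ has finite index. This image permutes the finitely many isomorphism classes of irreducible summands of the semisimple local system $R^if_*\mathbb C$ that extend over $C$. So $V$ is semisimple and MCG-finite, and Theorem A applies. For an abelian scheme, take $V=R^1f_*\mathbb C$ and recall that finite monodromy implies isotriviality.

(2) The subgroup $\mathrm{Mod}_g^1\subset\mathrm{Mod}_{g+1}$ is a central extension of $\mathrm{Aut}^+(\pi)$. Let $\tilde\pi$ be the preimage of $\pi$. Take a representation of dimension at most $e^{g/200}$, and let $V$ be a composition factor of its restriction to $\mathrm{Mod}_g^1$.

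Then $\mathrm{End}\,V$ is a semisimple representation of $\mathrm{Aut}^+(\pi)$. Its restriction to the normal subgroup $\pi$ is semisimple and MCG-finite, so it has finite image by Theorem A. Hence a finite-index subgroup of $\tilde\pi$ acts by scalars on every composition factor, and the image of $\tilde\pi$ is virtually solvable. But $\tilde\pi$ contains a nonabelian free group. ∎

## 7. Proof of Theorem B

Let $W$ be a nontrivial irreducible representation of $\pi$ with finite image. Let $\Gamma\subset\mathrm{Aut}^+(\pi)$ be a finite-index subgroup fixing the homomorphism $\pi\to\mathrm{GL}(W)$. Let $U\subset H^1(\pi,W)$ be a $\Gamma$-invariant subspace.

Let $E$ be the space of cocycles whose class lies in $U$. Write $\partial v$ for the coboundary $\gamma\mapsto\gamma v-v$. The formula $\gamma\cdot u=u+\partial(u(\gamma))$ makes $E$ a representation of $\pi$. It fits into an exact sequence
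$$0\to W\xrightarrow{\ \partial\ }E\to U\to0,$$
with trivial action on $U$. A cocycle is fixed by a subgroup exactly when it vanishes on that subgroup. In particular, $E^\pi=0$. The maps $u\mapsto u\circ\phi$, for $\phi\in\Gamma$, show that $E$ is MCG-finite.

**The example of rank $2g-1$.** Take $W$ to be a character of order two, and take $U=H^1(\pi,W)$, of dimension $2g-2$. Then $E$ is MCG-finite of rank $2g-1$. It is not semisimple, since $E^\pi=0$, so it has infinite image.

For the lower bound we need one more statement.

**Proposition 7.1.** *Let $g\ge10^7$ and $n=\dim W\le e^{g/10^5}$. If $\dim U\le4n$, then $U=0$.*

In particular, $H^1(\pi,W)$ has no nonzero vector with finite orbit. For unramified covers in large genus, this extends the range $\dim W<g$ of [LL3] to an exponential one.

*Proof.* Apply §5 to $E$, with $G$ the stabilizer of the subspace $W$. We have $N=\dim E\le5n$. Put $e_k=\mathbb E\dim E^{F_I}$ for $|I|=k$. Then $e_g=0$. The sequence $e_k$ is non-increasing. It is also convex, since imposing invariance under one more handle removes no more dimensions from a subspace than from a space containing it.

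Let $l=\lfloor g/4\rfloor$ and $l\le k\le2l$. Apply Proposition 5.2 to $\Lambda=E^{F_{\le k}}$. The intersection $\Lambda\cap a_{k+1}\Lambda$ contains $E^{F_{\le k+1}}$, so
$$\mathbb E\operatorname{dist}(\Lambda,\Phi)\le1152\,(e_k-e_{k+1}).$$

Put $T=F_{>k+l}$, which involves at least $l$ handles. Use Proposition 5.2(2), together with Corollary 5.3 for the unitary representations $W$ and $\mathrm{End}\,W$. Except with probability at most $\varepsilon=4000gn^6q^l$, all of the following hold:

- $\Phi$ is $T$-invariant;
- $\Lambda\cap W=0$;
- $W|_T$ is irreducible.

When they hold, $\Phi\cap W$ is $0$ or $W$. If it is $0$, then $\Phi\subset E^T$. If it is $W$, then $\operatorname{dist}(\Lambda,\Phi)\ge n\ge\frac14\dim\Lambda$. In both cases,
$$\dim\Lambda-\dim(\Lambda\cap E^T)\le4\operatorname{dist}(\Lambda,\Phi).$$
Taking expectations gives
$$e_k-e_{g-l}\le4608\,(e_k-e_{k+1})+N\varepsilon.$$
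By convexity, $e_{g-l}\le\frac l{g-k}e_k\le\frac12e_k$. Therefore $e_k\le10^4(e_k-e_{k+1})+2N\varepsilon$. Iterating from $k=l$ gives
$$e_{2l}\le2N\varepsilon+(1-10^{-4})^lN<\tfrac12,$$
where the last inequality follows from the bounds on $g$ and $n$.

Since also $e_{g-2l}\le e_{2l}$, after translating $(W,U,\Gamma)$ by a mapping class we may assume
$$E^{F_{\le2l}}=E^{F_{>2l}}=0.$$
Let $u\in E$, and let $\phi\in\mathrm{Mod}_{>2l}$ map into $\Gamma$. The cocycle $u\circ\phi-u\in E$ vanishes on $F_{\le2l}$, so it is zero. Thus the homomorphism
$$F_{>2l}\to\mathrm{GL}(W\oplus\mathbb C),\qquad\gamma\mapsto\begin{pmatrix}\gamma|_W&u(\gamma)\\0&1\end{pmatrix}$$
has finite orbit under $\mathrm{Mod}_{>2l}$. By Theorem 3.1 it has finite image, so $u$ agrees with a coboundary on $F_{>2l}$. Since $E^{F_{>2l}}=0$, the cocycle $u$ equals that coboundary. Hence $U=0$. ∎

*Proof of Theorem B.* Let $\rho$ be MCG-finite of rank $r\le2g-2$. Its semisimplification has finite image by Theorem A. It suffices to show that $\rho$ is semisimple.

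Suppose not. Then the extension formed by the first two layers of its socle filtration does not split. So there are isotypic components $A\otimes\mathbb C^a$ and $B\otimes\mathbb C^b$ of these layers, with $A$ and $B$ irreducible, whose extension class
$$\xi\in H^1(\pi,\mathrm{Hom}(B,A))\otimes\mathrm{Hom}(\mathbb C^b,\mathbb C^a)$$
is nonzero. Note that $a\dim A+b\dim B\le2g-2$.

Project to an irreducible summand $W$ of $\mathrm{Hom}(B,A)$ on which $\xi$ is nonzero. View the result as a linear map
$$\xi_W:\mathrm{Hom}(\mathbb C^b,\mathbb C^a)^*\to H^1(\pi,W).$$
Its image $U$ satisfies $0<\dim U\le ab$. Put $n=\dim W$.

Let $\Gamma\subset\mathrm{Aut}^+(\pi)$ be a finite-index subgroup that fixes the conjugacy class of $\rho$ and fixes its semisimplification as a homomorphism. For $\phi\in\Gamma$, an isomorphism $\rho\cong\rho\circ\phi$ preserves the socle filtration and the isotypic components of its layers. By Schur's lemma,
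$$\phi^*\circ\xi_W=\xi_W\circ k_\phi\quad\text{for some }k_\phi\in\mathrm{GL}_a\times\mathrm{GL}_b.$$
So $U$ is $\Gamma$-invariant. Moreover, the Zariski closure of the image of $\Gamma$ in $\mathrm{GL}(U)$ is a subquotient of $\mathrm{GL}_a\times\mathrm{GL}_b$.

*Case 1: $2n\ge g-1$.* Then $W$ is nontrivial, and
$$abn\le(a\dim A)(b\dim B)\le(g-1)^2\le4n^2 .$$
Hence $\dim U\le4n$ and $n\le g^2\le e^{g/10^5}$. This contradicts Proposition 7.1.

*Case 2: $2n\le g-2$.* By (M), $U=H^1(\pi,W)$, which has dimension at least $2g-2$. The Lie algebra of the monodromy on $U$ is a simple classical Lie algebra whose smallest nontrivial representation has dimension $\dim U$. It is a subquotient of $\mathfrak{gl}_a\oplus\mathfrak{gl}_b$, so by Levi's theorem it embeds in one of the two summands. Hence $\max(a,b)\ge2g-2$ and $r\ge a+b\ge2g-1$, a contradiction. ∎
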